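\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{model}[theorem]{Model}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V^\omega}
\newcommand{\Z}{\mathsf Z}
\newcommand{\ind}{\mathsf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\emp}{\varnothing}

\begin{document}

\title{\bf Zero sets of Lie algebras of analytic vector fields on real and complex manifolds of any dimension}
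\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a nontrivial analytic vector field on a connected real or complex manifold of any dimension, and let $K$ be a compact, relatively open subset of its zero set with nonzero Poincar\'e--Hopf index. Let $\G$ be a Lie algebra of analytic vector fields $Y$ that {\it track} $X$, meaning that $[Y,X]$ is a continuous multiple of $X$.
\smallskip

{\bf Theorem.} In the real case $\G$ has a zero in $K$ if it is supersolvable. In the complex case $K$ always contains a $\G$-orbit that is a flag manifold, and this orbit is a point if $\G$ is solvable.
\smallskip

{\bf Corollary.} Every analytic vector field tracking $X$, in particular every one commuting with $X$, has a zero in $K$.
\smallskip

This removes the restrictions on the dimension from theorems of Hirsch--Turiel and Bonatti. We also determine the connected Lie groups that have a fixed point in every analytic action on a compact manifold of nonzero Euler characteristic.
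\end{abstract}

\tableofcontents

\section{Introduction}\label{se1}

The Poincar\'e--Hopf index detects zeros of a single vector field. Under suitable bracket relations it also detects common zeros of several. On compact surfaces this was shown by {\sc Lima} \cite{Lima} for abelian Lie algebras and by {\sc Plante} \cite{Plante} for nilpotent ones. In higher dimensions there are the fixed point theorems of {\sc Borel} \cite{Borel} and {\sc Sommese} \cite{Sommese} for solvable groups, which need an algebraic or K\"ahler structure. Here we assume only analyticity.

Manifolds are analytic over the ground field $\FF=\RR$ or $\CC$ and have no boundary, unless we say otherwise. Dimensions are taken over $\FF$, and ``smooth'' means $C^\infty$. The Lie algebra of analytic vector fields on $N$ is $\V(N)$, and $\Z(\cdot)$ is the set of zeros of a vector field or of common zeros of a family.

An {\em $X$-block} is a compact, relatively open subset $K$ of $\Z(X)$. Its {\em index} $\ind_K(X)$ is the algebraic number of zeros near $K$ of a small generic perturbation of $X$. The block is {\em essential} if $\ind_K(X)\ne0$. By the Poincar\'e--Hopf Theorem, on a compact manifold $N$ the block $\Z(X)$ has index $\chi(N)$.

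\begin{theorem*}[{\sc Bonatti} \cite{Bonatti}]
If $X,Y$ are commuting analytic vector fields on a real manifold of dimension at most $4$, then $Y$ has a zero in each essential $X$-block.
\end{theorem*}

One says that $Y$ {\em tracks} $X$ if $[Y,X]=fX$ for a continuous $\FF$-valued function $f$. A family tracks $X$ if all its members do.

\begin{theorem*}[{\sc Hirsch \& Turiel} \cite{HT}]
Let $X$ be a nontrivial analytic vector field on a connected real or complex $2$-manifold, $K$ an essential $X$-block, and $\G$ a finite-dimensional Lie algebra of analytic vector fields tracking $X$. Then $\G$ has a zero in $K$, except possibly when $\FF=\CC$, the index of $K$ is positive and even, and $\mathfrak{sl}(2,\CC)$ is a quotient of $\G$.
\end{theorem*}

The same authors later extended the real case to smooth nowhere flat vector fields on surfaces, with no restriction on $\G$ \cite{HT2}. {\sc Hirsch} \cite{Hab} treated abelian algebras of analytic vector fields on real $3$-manifolds. Commuting fields of finite differentiability on $3$-manifolds are studied in \cite{BS,ABS}.

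A finite-dimensional Lie algebra is {\em supersolvable} if it has a complete flag of ideals. Over $\CC$ this is the same as solvable. A Lie algebra is {\em locally supersolvable} if each finite subset lies in a supersolvable subalgebra. Nilpotent Lie algebras of any dimension are examples. A {\em flag manifold} is a quotient of a complex semisimple group by a parabolic subgroup, possibly a point.

Our standing hypotheses are:
{\em\begin{itemize}
\item $M$ is a connected real or complex manifold of dimension $n\ge1$,
\item $X\in\V(M)$ is nontrivial and $K$ is an $X$-block,
\item $\G\subset\V(M)$ is a Lie algebra over $\FF$, of finite or infinite dimension, that tracks $X$.
\end{itemize}}

\begin{theorem}[\sc Main]\label{th:main}
Let $K$ be essential. Then $\Z(\G)\cap K\ne\emp$ under either of the following conditions:
\begin{description}
\item[(R)] $\FF=\RR$, and $\G$ is locally supersolvable or $n\le2$.
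\item[(C)] $\FF=\CC$, and no finite-dimensional simple quotient of $\G$ has a proper parabolic subalgebra of codimension less than $n$.
\end{description}
Moreover, if $\FF=\CC$ and $\G$ is arbitrary, $K$ contains a $\G$-orbit that is a flag manifold.
\end{theorem}

For $n=2$, condition (C) says that $\mathfrak{sl}(2,\CC)$ is not a quotient of $\G$. The clause ``positive and even'' in the theorem of Hirsch and Turiel is recovered in Remark \ref{re:even}.

Theorem \ref{th:main} comes from a formula that holds for every $\G$. A {\em $\G$-manifold} is a manifold $N$ with a homomorphism $\G\to\V(N)$, $Y\mapsto Y_N$. An analytic map $\psi\colon N\to M$ is {\em equivariant} if $d\psi\circ Y_N=Y\circ\psi$ for all $Y\in\G$.

\begin{theorem}\label{th:index}
There are finitely many compact connected $\G$-manifolds $N_j$ of dimension less than $n$, each having an equivariant map to $M$ with image in $K$, such that
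\[
\ind_K(X)=\sum_j m_j\,\chi(N_j).
\]
Here $m_j\in\ZZ$ if $\FF=\CC$, and $m_j\in\ZZ[\frac12]$ if $\FF=\RR$.
\end{theorem}

Both theorems are proved in Section \ref{se5}. The starting point is the formula of {\sc Morse} \cite{Morse} (see also {\sc Pugh} \cite{Pugh}), which writes an index as an alternating sum of Euler characteristics of regions of decreasing dimension. These regions depend on choices that $\G$ does not respect. Repeated use of canonical resolution of singularities lets us define them by monomials along a $\G$-invariant divisor. Their contributions can then be computed on the strata of that divisor.

The hypotheses of Theorem \ref{th:main} are optimal in the following sense (see Section \ref{se2}).

\begin{theorem}\label{th:sharp}
Let $\mathfrak g$ be an abstract Lie algebra. In each of the following cases there are $M,X,K,\G$ as above, with $\G$ a homomorphic image of $\mathfrak g$, such that $K$ is essential and $\Z(\G)=\emp$:
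\begin{description}
\item[(a)] $\FF=\CC$ and $\mathfrak g$ violates {\em(C)} for the given $n$.
\item[(b)] $\FF=\RR$, $\mathfrak g$ is finite-dimensional and solvable but not supersolvable, and $n\ge3$.
\item[(c)] $\FF=\RR$, $\mathfrak g$ is finite-dimensional and not solvable, and $n$ is large enough.
\end{description}
\end{theorem}

Bonatti's theorem now holds in every dimension:

\begin{corollary}\label{co:one}
If $K$ is essential, every analytic vector field $Y$ tracking $X$ has a zero in $K$. For $\FF=\RR$ the same is true of every smooth $Y$ such that $[Y,X]=fX$ with $f$ smooth.
\end{corollary}

The first assertion is Theorem \ref{th:main} with $\G=\FF Y$. The second is proved in Section \ref{se5}.

\subsection{Lie group actions}

\begin{theorem}\label{th:group}
For a connected Lie group $G$ over $\FF$ the following are equivalent:
\begin{description}
\item[(a)] Every $\FF$-analytic action of $G$ on a compact manifold of nonzero Euler characteristic has a fixed point.
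\item[(b)] The Lie algebra of $G$ is supersolvable (for $\FF=\CC$: solvable).
\end{description}
\end{theorem}

\begin{proof}
Since $G$ is connected, its fixed points are the zeros of the infinitesimal action. So (b) implies (a) by Lemma \ref{le:fix}. The converse is Lemma \ref{le:nofix}.
\end{proof}

For real surfaces, (b)$\Rightarrow$(a) is due to {\sc Hirsch \& Weinstein} \cite{HW}, and for complex surfaces to \cite{HT}. {\sc Hirsch} \cite{Hnil} asked whether a connected nilpotent Lie group can act without fixed point on a compact manifold of dimension greater than $2$ and nonzero Euler characteristic. Theorem \ref{th:group} shows that no such action is analytic.

\begin{remark}
Analyticity cannot be dropped from Theorems \ref{th:main} and \ref{th:group}: the connected affine group of the line acts smoothly without fixed point on every compact surface (see \cite{Lima,Plante} and the discussion in \cite{HT}). We do not settle the conjecture of \cite{BS} on commuting fields that are both merely differentiable.
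\end{remark}

\section{Lie algebras with no common zero}\label{se2}

\begin{model}\label{mo}
Let $N$ be a compact connected $\mathfrak g$-manifold with $\chi(N)\ne0$ on which $\mathfrak g$ has no zero. On $M=N\times\FF^r$, $r\ge1$, let $\mathfrak g$ act on the first factor and let $X$ be the radial vector field of the second. Then $X$ commutes with $\mathfrak g$, and $N\times\{0\}$ is an $X$-block of index $\chi(N)$.
\end{model}

\begin{lemma}\label{le:nofix}
Let $G$ be a connected Lie group over $\FF$ whose Lie algebra $\mathfrak g$ is not supersolvable. Then $G$ acts analytically without fixed point on a flag manifold if $\FF=\CC$, and on some $\RR P^{2m}$ if $\FF=\RR$. In the real solvable case one can take $m=1$.
\end{lemma}

\begin{proof}
In each case below the resulting transformation group has trivial center. It therefore suffices to define the action of $\mathfrak g$.

If $\FF=\CC$, take a flag manifold of positive dimension of a simple quotient of $\mathfrak g$.

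Suppose $\FF=\RR$ and $\mathfrak g$ has a simple quotient $\mathfrak s$. Consider the irreducible representation of $\mathfrak s\otimes\CC$ whose highest weight is the sum of the $p$ positive roots. By Weyl's formula it has dimension $3^p$. It is self-conjugate, because this weight is fixed by all diagram automorphisms. Having odd dimension, it is of real type. So $\mathfrak s$ acts irreducibly on $\RR^{3^p}$ and has no zero on the associated projective space.

Finally suppose $\mathfrak g$ is real and solvable. Passing to a quotient, assume that all its proper quotients are supersolvable. A minimal ideal $\mathfrak a$ is then abelian of dimension $2$. For some $Y\in\mathfrak g$ the eigenvalues of $\operatorname{ad}Y$ on $\mathfrak a$ are nonreal, while those on $\mathfrak g/\mathfrak a$ are real. The generalized eigenspaces of the real eigenvalues add up to a subalgebra complementary to $\mathfrak a$. Hence $\mathfrak g$ acts on the plane $\mathfrak a$ by affine vector fields, and these extend to $\RR P^2$. The translations have no common zero in the plane, and $Y$ has no zero at infinity.
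\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Flag manifolds and even-dimensional real projective spaces have positive Euler characteristic. In case (a), apply Model \ref{mo} to the flag manifold of dimension less than $n$ given by the failure of (C). In cases (b) and (c), apply it to the manifolds of Lemma \ref{le:nofix}.
\end{proof}

\begin{remark}
Theorem \ref{th:index} and Model \ref{mo} give an exact criterion for each fixed $n$. All homomorphic images of $\mathfrak g$ satisfy $\Z(\G)\cap K\neq\emp$, for all essential blocks in dimension $n$, if and only if $\mathfrak g$ has a zero on every compact $\mathfrak g$-manifold of dimension less than $n$ and nonzero Euler characteristic. For $\FF=\RR$ and $n=3,4$ only surfaces matter, and for these the finite-dimensional exceptions were listed by {\sc Turiel} \cite{Turiel}.
\end{remark}

\begin{proposition}\label{pr:hyp}
Let $\FF=\CC$ and $n\ge2$, and let $O\subset K$ be a $\G$-orbit that is a compact submanifold of dimension $n-1$. Then $O$ is a connected component of $K$, and $\ind_O(X)$ is $\chi(O)$ times a positive integer.
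\end{proposition}

\begin{proof}
The local flows of $\G$ preserve $X$ up to nowhere zero factors; see (\ref{eq:flow}) below. So the points of $O$ lying on other irreducible components of $K$ form a proper invariant subset of $O$, which must be empty.

Let $L$ be the line bundle of the divisor $O$, with canonical section $s$. Near $O$ write $X=\sigma(s^m)$, where $m\geq1$ and $\sigma\colon L^m\to TM$ is not identically zero on $O$. By transitivity $\sigma$ has no zero on $O$, and its image is everywhere transverse or everywhere tangent to $O$. Since Euler classes are multiplicative,
\[
\ind_O(X)=m\int_O c_{n-1}(TM/L^m).
\]
In the transverse case this is $m\chi(O)$. In the tangent case it is $\int_O c_1(L^m)\,c_{n-2}(TO/L^m)=\chi(O)$.
\end{proof}

\begin{remark}\label{re:even}
Let $\FF=\CC$ and $n=2$, and suppose $K$ is essential and $\Z(\G)\cap K=\emp$. By Theorem \ref{th:main} and Proposition \ref{pr:hyp}, each essential component of $K$ is an orbit isomorphic to $\CC P^1$ with positive even index. So $\ind_K(X)$ is positive and even, as in \cite{HT}.
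\end{remark}

\begin{example}
Both restrictions on the index disappear when $n=3$. Apply Model \ref{mo} to $\mathfrak{sl}(2,\CC)$. The projective plane of binary quadratic forms gives index $3$. The product of $\CC P^1$ with a curve of genus $2$ gives index $-4$.
\end{example}

\section{Consequences of tracking}\label{se3}

In this section and the next we replace $M$ by a neighborhood of $K$ in which $\Z(X)=K$. Note that $K$ is nowhere dense.

If $[Y,X]=fX$ and $\phi_t$ is the local flow of $Y$, then $\frac d{dt}\phi_t^*X=(f\circ\phi_t)\,\phi_t^*X$. Hence
\begin{equation}\label{eq:flow}
\phi_t^*X=\exp\Big(\int_0^tf\circ\phi_s\,ds\Big)X,
\end{equation}
and in particular $K$ is invariant under $\phi_t$.

An {\em ideal} on a manifold will mean a coherent sheaf of ideals of analytic functions. We say that $Y$ {\em preserves} $\I$ if $Y\I\subset\I$. For analytic $Y$ the local flow then preserves $\I$ as well, since a system of generators satisfies a linear differential equation along it. An ideal preserved by all of $\G$ is {\em invariant}.

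\begin{lemma}\label{le:ideal}
There is an invariant ideal $\I$ on $M$ with zero set $K$.
\end{lemma}

\begin{proof}
Let $\I$ be generated by the components of all the fields
\[
T=[Y_1,[Y_2,\dots,[Y_r,X]\dots]],\qquad r\ge0,\quad Y_i\in\G.
\]
These fields vanish on $K$ because $K$ is invariant, so the zero set of $\I$ is $K$. The ring of functions analytic near a compact cube is Noetherian ({\sc Frisch} \cite{Frisch}). Hence locally finitely many of these components generate $\I$, and $\I$ is coherent. Invariance follows from the coordinate formula $Y(T^i)=[Y,T]^i+T(Y^i)$.
\end{proof}

We use the canonical form of Hironaka's principalization theorem.

\begin{theorem*}[{\sc Bierstone \& Milman} {\cite[Theorem 1.10 and \S13]{BM}}; see also \cite{Wl}]
Let $\mathcal J$ be an ideal on a real or complex manifold $P$, with compact nowhere dense zero set $Z$. There is a finite sequence of blowups, with compact smooth centers lying over $Z$, such that:
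\begin{itemize}
\item the preimage of $Z$ is the union of the exceptional hypersurfaces, which are smooth and have normal crossings;
\item the pullback of $\mathcal J$ is locally generated by a monomial in their equations;
\item every isomorphism between open subsets of $P$ that preserves $\mathcal J$ lifts through the whole sequence.
\end{itemize}
\end{theorem*}

Apply the last property to local flows. It shows that an analytic vector field preserving $\mathcal J$, even one defined only on an open subset, is tangent to the successive centers and lifts to every stage. The lift is tangent to each exceptional hypersurface.

If $\mathcal J$ is a product of ideals, each factor also becomes locally monomial. Indeed, in a local domain a factor of a nonzero principal ideal is principal, and here its generator divides a monomial.

\begin{proposition}\label{pr:tower}
There exist a composition $\pi\colon\tM\to M$ of finitely many blowups with compact smooth centers over $K$, ideals $\I_1,\dots,\I_{n+1}$ on $\tM$, and smooth functions $a_1,\dots,a_n\colon M\setminus K\to\FF$ with the following properties.
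\begin{description}
\item[(a)] $D=\pi^{-1}(K)$ is a union of compact smooth hypersurfaces $D_1,\dots,D_b$ with normal crossings. The algebra $\G$ lifts to each stage and is tangent to all the centers and to all $D_j$.
\item[(b)] Each $\I_k$ is locally generated by a monomial $h_k$ in the equations of the $D_j$. The zero set of $\I_1$ is $D$.
\item[(c)] Identify $\tM\setminus D$ with $M\setminus K$, and let $w$ be the length of $X$ for a smooth metric on $\tM$. Near each point of $\tM$ there is a constant $C$ such that, off $D$ and for $k\le n$,
\[
\Big|a_k-\frac{X(h_k)}{h_k}\Big|\le Cw,\qquad |h_{k+1}a_k|\le Cw,
\]
and $a_k\ne0$ wherever $|h_{k+1}|<1/C$.
\end{description}
\end{proposition}

\begin{proof}
Let $M_1\to M$ principalize the ideal of Lemma \ref{le:ideal}, and let $\I_1$ be the pullback of that ideal. We keep the same letter for an ideal and its further pullbacks. Suppose $M_k$ has been constructed, with a lift of $\G$ and invariant locally principal ideals $\I_1,\dots,\I_k$ that are trivial off the preimage $K_k$ of $K$.

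The field $X$ is meromorphic on $M_k$. So it is locally a meromorphic multiple of an analytic field $\xi$ whose components $\xi^1,\dots,\xi^n$ have no common factor at any point. By unique factorization, every analytic field collinear with $\xi$ is an analytic multiple of $\xi$. Thus $\xi$ is unique up to a unit, and off $K_k$ it is a unit times $X$. For $Y\in\G$ we have $[Y,\xi]\wedge\xi=0$ off $K_k$, hence everywhere. Therefore $[Y,\xi]=\mu\xi$ with $\mu$ analytic.

Let $h$ be a local generator of $\I_k$, and put
\[
\A_k=(h\xi^1,\dots,h\xi^n),\qquad \B_k=\A_k+\big(\xi(h)\big).
\]
These ideals do not change when $h$ or $\xi$ is multiplied by a unit, so they are defined on all of $M_k$. They are trivial off $K_k$. They are also invariant, because if $Yh=\lambda h$ and $g$ is any function, then
\begin{equation}\label{eq:inv}
\begin{aligned}
Y\big(h\,\xi(g)\big)&=(\lambda+\mu)\,h\,\xi(g)+h\,\xi(Yg),\\
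Y\big(\xi(h)\big)&=(\lambda+\mu)\,\xi(h)+h\,\xi(\lambda).
\end{aligned}
\end{equation}

Let $M_{k+1}\to M_k$ principalize $\A_k\B_k\I_1\cdots\I_k$, whose zero set is $K_k$. On $M_{k+1}$ the ideals $\A_k\subset\B_k$ are locally monomial. So $\I_{k+1}:=\A_k\B_k^{-1}$ is an invariant, locally monomial ideal. With $\tM=M_{n+1}$ we obtain (a) and (b).

For (c), choose a smooth partition of unity $\{\varphi_\alpha\}$ on $M_k$, with a generator $h_\alpha$ of $\I_k$ defined near the support of each $\varphi_\alpha$. Put
\[
a_k=\sum_\alpha\varphi_\alpha\,\frac{X(h_\alpha)}{h_\alpha}.
\]
Let $w_k$ be the length of $X$ for a smooth metric on $M_k$. Locally on $\tM$ we have $w_k=O(w)$. Two generators of $\I_k$ differ by a unit, so $a_k=X(h)/h+O(w_k)$ locally on $M_k$. On $\tM$ the functions $h$ and $h_k$ also differ by a unit, which gives the first estimate.

Write $\asymp$ for equality up to factors locally bounded above and below. Then
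\[
|h_{k+1}|\asymp\frac{|h\xi|}{|h\xi|+|\xi(h)|}
=\frac{w_k}{w_k+|X(h)/h|}\asymp\frac{w_k}{w_k+|a_k|},
\]
where $|h\xi|$ is measured in $M_k$. This gives the other two assertions.
\end{proof}

\section{Computation of the index}\label{se4}

Fix the objects of Proposition \ref{pr:tower}. The {\em strata} of $D$ are the connected components of the sets
\[
\bigcap_{j\in J}D_j\setminus\bigcup_{j\notin J}D_j,\qquad J\ne\emp.
\]
There are finitely many. A chart $(y,x)$ is {\em adapted} if the $D_j$ meeting it are the hyperplanes $x_j=0$. A smooth vector field is {\em logarithmic} if in adapted charts it is a combination of the $\partial/\partial y_l$ and the $x_j\,\partial/\partial x_j$ with smooth $\FF$-valued coefficients. Such a field is tangent to the strata.

\subsection{An auxiliary vector field}

\begin{lemma}\label{le:V}
There is a logarithmic vector field $V$ on $\tM$ with exactly one zero $p_S$ on each stratum $S$, such that in an adapted chart centered at $p_S$
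\begin{equation}\label{eq:V}
V=V_S(y)+\sum_jx_j\frac{\partial}{\partial x_j},\qquad V_S=V|S.
\end{equation}
\end{lemma}

\begin{proof}
Start from any logarithmic field and treat the strata in order of increasing dimension. When we reach $S$, the only zeros on $\overline S\setminus S$ are points $p_{S'}$ already constructed. By (\ref{eq:V}) they are isolated zeros in $\tM$. So $V|S$ has a compact zero set.

We can change $V|S$ on a compact set so that it has exactly one zero, possibly degenerate. This is clear if $S$ is a point, an interval or a circle. Otherwise make the zeros finite in number, enclose them in a ball of the connected manifold $S$, and extend the field radially from the boundary sphere, with a factor flat at the center.

The change extends to a logarithmic field whose support misses all the other strata of dimension at most $\dim S$. Finally, a cutoff near $p_S$ produces (\ref{eq:V}) without altering $V|S$.
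\end{proof}

Let $\iota_S$ be the index of $V_S$ at $p_S$, equal to $1$ if $S$ is a point. Our aim is:

\begin{proposition}\label{pr:comb}
$\ind_K(X)$ is an integral linear combination of the numbers $\iota_S$ and of the Euler characteristics of the connected components of the centers of $\pi$.
\end{proposition}

\subsection{Level sets}

Around the points $p_S$ choose boxes $B_S\times B'_S$ with disjoint closures on which (\ref{eq:V}) holds. Here $B_S$ is a ball in the variables $y$ and $B_S'$ a ball in the variables $x$. By partitions of unity choose:
\begin{itemize}
\item a smooth Riemannian or Hermitian metric $\langle\,,\rangle$ on $\tM$, linear in the first variable and standard in the boxes;
\item functions $\rho_1,\dots,\rho_{n+1}$ on $\tM$, locally of the form $\rho_i=e^{u_i}|h_i|$ with $u_i$ smooth and real, and with $u_i=0$ in the boxes.
\end{itemize}
Off $D$ let $\theta_i$ be the $\FF$-linear $1$-form with real part $d\log\rho_i$. Locally it is $dh_i/h_i$ plus a form that is smooth across $D$. Define the vector field $\nu_i$ by $\theta_i=\langle\,\cdot\,,\nu_i\rangle$.

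We work in a compact neighborhood $U$ of $D$ containing the boxes. On $U\setminus D$ the functions $\theta_i(V)$ are bounded, and Proposition \ref{pr:tower}(c) gives, for $i\le n$,
\begin{equation}\label{eq:a}
|\theta_i(X)-a_i|\le Cw,\qquad \rho_{i+1}|a_i|\le Cw,\qquad a_i\ne0\ \text{ where }\rho_{i+1}<1/C.
\end{equation}
Cover $U$ by finitely many charts with coordinates $|z_j|\le1$ in which, uniformly,
\[
\rho_i\asymp\prod_j|z_j|^{m_{ij}},\qquad\theta_i=\sum_jm_{ij}\frac{dz_j}{z_j}+O(1).
\]
Let $m\ge1$ bound all the sums $\sum_jm_{ij}$. For small $\delta>0$ define $\eps_1<\dots<\eps_{n+2}$ by
\[
\eps_{n+2}=1,\qquad\eps_i=(\delta\,\eps_{i+1})^m.
\]
From now on $C$ denotes various constants independent of $\delta$. Put $W_0=U$ and
\[
W_k=\{p\in U:\rho_i(p)=\eps_i\text{ for }1\le i\le k\},\qquad
R_k=\{p\in W_k:\rho_{k+1}(p)\le\eps_{k+1}\}.
\]
Then $R_0$ is a neighborhood of $D$ that shrinks to $D$ as $\delta\to0$, and $W_k$ misses $D$ for $k\ge1$.

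\begin{lemma}\label{le:est}
Let $\delta$ be small and $1\le k\le n+1$. If $v=\sum_{i\le k}c_i\nu_i$ at a point of $W_k$, with $c_i\in\FF$, then
\[
|c_i|\le C\delta\,\eps_{i+1}|v|\qquad(i=1,\dots,k).
\]
\end{lemma}

\begin{proof}
Work in one of the charts. As $\rho_i=\eps_i$ is small, some $m_{ij}$ is positive. Among such $j$ let $j(i)$ minimize $|z_j|$. Then $|z_{j(i)}|^m\le C\eps_i$, that is,
\[
|z_{j(i)}|\le C\delta\,\eps_{i+1}.
\]
If $i<l\le k$ then $m_{l,j(i)}=0$, since otherwise $\eps_l=\rho_l\le C|z_{j(i)}|\le C\delta\eps_l$.

Take the inner product of $z_{j(i)}\partial/\partial z_{j(i)}$ with $v$. Writing $|c|=\max_l|c_l|$, we get
\[
\Big|\sum_{l\le i}m_{l,j(i)}\,\overline c_l\Big|\le C\delta\,\eps_{i+1}\big(|v|+|c|\big).
\]
This system is triangular, with diagonal entries at least $1$. By induction on $i$ we obtain $|c_i|\le C\delta\eps_{i+1}(|v|+|c|)$. For small $\delta$ this forces $|c|\le|v|$, and the lemma follows.
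\end{proof}

In particular $\theta_1,\dots,\theta_k$ are linearly independent over $\FF$ along $W_k$. Hence $W_{n+1}=\emp$, and for $0\le k\le n$:
\begin{itemize}
\item $R_k$ is a compact smooth real manifold with boundary $W_{k+1}$.
\item $H_k=\ker\theta_1\cap\dots\cap\ker\theta_k$ is an $\FF$-vector bundle of rank $n-k$ over $W_k$, with $H_0=T\tM$.
\item Over $W_{k+1}$ there is an orthogonal splitting $H_k=H_{k+1}\oplus\FF\eta_k$, where $\eta_k\neq0$ is the orthogonal projection of $\nu_{k+1}$ to $H_k$.
\end{itemize}
Moreover $a_1,\dots,a_k$ have no zero on $R_k$, by (\ref{eq:a}).

Let $X_k$ be the orthogonal projection of $X$ to $H_k$. Thus $X_0=X$, which we consider only off $D$.

\begin{lemma}\label{le:zeros}
Let $\delta$ be small and $1\le k\le n$. At each zero of $X_k$ on $W_k$ we have $\rho_{k+1}<\eps_{k+1}$ and
\[
X_{k-1}=c\,\eta_{k-1}\quad\text{with}\quad\operatorname{Re}(\overline c\,a_k)>0.
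\]
\end{lemma}

\begin{proof}
At such a point $X=\sum_{i\le k}c_i\nu_i$, so $X_{k-1}=c_k\eta_{k-1}$ and
\[
0<w^2=\sum_{i\le k}\overline c_i\,\theta_i(X).
\]
Lemma \ref{le:est} gives $|c_i|\le C\delta\eps_{i+1}w$. For $i<k$ we have $\rho_{i+1}=\eps_{i+1}$, so $|a_i|\le Cw/\eps_{i+1}$ by (\ref{eq:a}). Using also the first estimate of (\ref{eq:a}), we find
\[
|w^2-\overline c_ka_k|\le C\delta w^2.
\]
Hence $\operatorname{Re}(\overline c_ka_k)\ge w^2/2$. It follows that $|a_k|\ge w/(C\delta\eps_{k+1})$, and then (\ref{eq:a}) gives $\rho_{k+1}\le C\delta\eps_{k+1}<\eps_{k+1}$.
\end{proof}

\subsection{Morse's formula}

Let $s$ be a nowhere zero section of $H_k$ over $\partial R_k$. Extend it to $R_k$, transversally to the zero section, and let $Z$ be the zero set of the extension. Define an integer $e_k(s)$ as follows.
\begin{itemize}
\item If $\FF=\RR$, then $H_k=TR_k$. Let $e_k(s)$ be the sum of the indices of those points of $Z$ at which $a_1,\dots,a_k$ are all negative.
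\item If $\FF=\CC$, orient $R_0$ by the complex structure and $R_{k+1}$ as a part of $\partial R_k$. Then $Z$ is a closed oriented manifold of real dimension $k$. Let $e_k(s)$ be the degree of the map $(a_i/|a_i|)_{i\le k}\colon Z\to(S^1)^k$.
\end{itemize}
In both cases
\[
e_k(s)=\beta_k[Z],\qquad\beta_k=a_1^*u\cup\dots\cup a_k^*u\in H^*(R_k;\ZZ),
\]
where $u\in H^*(\FF\setminus\{0\};\ZZ)$ is dual to the negative real half-line and $\beta_0=1$. In other words, $e_k(s)$ is the product of $\beta_k$ and the relative Euler class of $(H_k,s)$, evaluated on $[R_k,\partial R_k]$. In the real case the last two classes have coefficients twisted by the orientation.

So $e_k(s)$ depends only on the homotopy class of $s$. It can be computed from any continuous extension, by adding the contributions of disjoint compact pieces of its zero set.

We will use the following way of computing $e_k(\eta_k)$. Attach a collar $W_{k+1}\times[0,T]$ to $R_k$, obtaining a manifold $\widehat R_k$, and pull $H_k$ and $\beta_k$ back to it. Extend any section $s$ of $H_k$ over $R_k$ by $s+t\eta_k$ on the collar, and call the result $\hat s$. For large $T$ the boundary value of $\hat s$ is homotopic to $\eta_k$. So the zeros of $\hat s$ contribute $e_k(\eta_k)$ in total.

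\begin{lemma}\label{le:morse}
For small $\delta$ and suitable signs, $\displaystyle e_0(X)=\sum_{k=0}^n\pm\,e_k(\eta_k)$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:zeros}, $X_k$ has no zero on $\partial R_k$; for $k=0$ this is obvious. As $\partial R_n=\emp$, we have $e_n(X_n)=e_n(\eta_n)$. So it suffices to prove that
\[
e_k(\eta_k)=e_k(X_k)\pm e_{k+1}(X_{k+1})\qquad(k<n).
\]
Take a section $s$ over $R_k$ equal to $X_k$ on the boundary. The zeros of $\hat s$ in $R_k$ contribute $e_k(X_k)$.

On $W_{k+1}$ write $X_k=X_{k+1}+c\,\eta_k$. On the collar, $\hat s$ is then the section $(X_{k+1},c+t)$ of $H_{k+1}\oplus\FF$. Perturb $X_{k+1}$ slightly so that it is transverse to zero, with zero manifold $Z'$. By Lemma \ref{le:zeros}, $Z'$ lies in the interior of $R_{k+1}$, and $c$ and $a_{k+1}$ are homotopic as maps $Z'\to\FF\setminus\{0\}$.

The zeros in the collar are the pairs $(p,t)$ with $p\in Z'$ and $c(p)=-t$. They correspond to the preimage of the negative half-line under $c|Z'$. Their contribution is therefore
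\[
\pm(\beta_k\cup c^*u)[Z']=\pm\beta_{k+1}[Z']=\pm e_{k+1}(X_{k+1}),
\]
with a sign that depends only on the orientation conventions.
\end{proof}

\begin{lemma}\label{le:local}
For small $\delta$, each $e_k(\eta_k)$ is an integral linear combination of the numbers $\iota_S$.
\end{lemma}

\begin{proof}
Let $s$ be the orthogonal projection of $V$ to $H_k$. A zero of $\hat s$ lies over a point of $W_l$, with $l=k$ or $k+1$, at which $V=\sum_{i\le l}c_i\nu_i$. Since the $\theta_i(V)$ are bounded, Lemma \ref{le:est} gives
\[
|V|^2=\sum_{i\le l}\overline c_i\,\theta_i(V)\le C\delta|V|.
\]
So $|V|\le C\delta$ at this point of $R_0$. The only zeros of $V$ on $D$ are the $p_S$. Hence, for small $\delta$, all zeros of $\hat s$ lie over compact subsets of the open boxes.

In the box $B_S\times B_S'$ the functions $\rho_i$ depend only on $x$, and the metric is standard. So the part of $\widehat R_k$ over the box is a product $B_S\times R'$. There $H_k=TB_S\oplus H'$ for a bundle $H'$ over $R'$. By (\ref{eq:V}) we have $\hat s=(V_S,s')$, where $s'$ is a section of $H'$ with compact zero set.

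Since $B_S$ is contractible, $\beta_k$ is pulled back from $R'$ on this product. By the product formula for Euler classes, the box contributes $\iota_S$ times an integer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:comb}]
Fix $\delta$ small enough for all the lemmas. The set $\pi(R_0)$ is a compact neighborhood of $K$ in $M$, and $\pi$ identifies it with $R_0$ near the boundary $W_1$. The difference between the indices of $X$ and of the outward field $\eta_0$ depends only on these fields along $W_1$, since it is the contribution of the collar. By the Poincar\'e--Hopf Theorem,
\[
\ind_K(X)-\chi(\pi(R_0))=e_0(X)-\chi(R_0).
\]
Blowing up a compact connected center $N$ of codimension $r$ changes the Euler characteristic by $(\chi(\FF P^{r-1})-1)\chi(N)$. So $\chi(R_0)-\chi(\pi(R_0))$ is an integral combination of the Euler characteristics of the components of the centers. Lemmas \ref{le:morse} and \ref{le:local} account for $e_0(X)$.
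\end{proof}

\section{Proofs of the main theorems}\label{se5}

\subsection{Proof of Theorem \ref{th:index}}

The components of the centers are compact $\G$-manifolds of dimension less than $n$ that map equivariantly into $K$. By Proposition \ref{pr:comb} it remains to express the numbers $\iota_S$ through such manifolds. We attach one, called $Q_S$, to each stratum.

If $\FF=\CC$, let $Q_S=\overline S$. This is a component of an intersection of hypersurfaces $D_j$. So it is a compact submanifold to which $\G$ and $V$ are tangent. By (\ref{eq:V}) and the Poincar\'e--Hopf Theorem,
\[
\chi(Q_S)=\iota_S+\sum_{S'\subset\overline S\setminus S}\iota_{S'}.
\]
By induction on $\dim S$, each $\iota_S$ is an integral combination of the $\chi(Q_{S'})$.

If $\FF=\RR$ we use the familiar construction by reflections (compare \cite{Davis}). Let $\widehat S$ be the compact manifold with corners that completes $S$. A point $q\in\widehat S$ is a point of $\overline S$ together with a local component of $S$ at that point. Let $J(q)$ be the set of those $j$ for which $D_j$ contains the point but does not contain $S$. After changes of sign, adapted charts give coordinates $(y,x)$ on $\widehat S$ near $q$, with $x_j\ge0$ for $j\in J(q)$. Put
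\[
Q_S=\big(\widehat S\times\{\pm1\}^b\big)/\sim,
\]
where $(q,\sigma)\sim(q,\sigma')$ if $\sigma_j=\sigma'_j$ for all $j\notin J(q)$.

Use $y$ and $t_j=\sigma_j\sqrt{x_j}$, $j\in J(q)$, as coordinates on $Q_S$. A change of adapted chart multiplies each $x_j$ by a positive analytic function. So these coordinates make $Q_S$ a compact analytic manifold without boundary. The natural map $Q_S\to\tM$ is given by $x_j=t_j^2$, so it is analytic. Since $x_j\,\partial/\partial x_j$ lifts to $\frac12t_j\,\partial/\partial t_j$, the algebra $\G$ lifts analytically to $Q_S$, and $V$ lifts smoothly.

The zeros of the lift of $V$ are the points lying over the $p_{S'}$ with $S'\subset\overline S$. By (\ref{eq:V}) such a zero has index $\iota_{S'}$. There are $2^b$ of them over $p_S$. Hence
\[
\chi(Q_S)=2^b\iota_S+\sum_{\dim S'<\dim S}r_{S'}\,\iota_{S'}
\]
for some integers $r_{S'}$. By induction, $\iota_S$ is a combination of the $\chi(Q_{S'})$ with coefficients in $\ZZ[\frac12]$.

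In both cases take for the $N_j$ the components of the centers and of the manifolds $Q_S$.\qed

\subsection{Proof of Theorem \ref{th:main}}

\begin{lemma}\label{le:fix}
Let $\mathfrak g$ be supersolvable over $\FF$ and let $N$ be a compact $\mathfrak g$-manifold with $\chi(N)\ne0$. Then $\mathfrak g$ has a zero in $N$.
\end{lemma}

\begin{proof}
We may assume that $N$ is connected, and we use induction on $\dim N$. There is nothing to prove if $\mathfrak g$ acts trivially, in particular if $N$ is a point.

Otherwise the image of $\mathfrak g$ in $\V(N)$ contains a nontrivial field $X'$ that spans an ideal. So this image tracks $X'$, and the block $\Z(X')$ has index $\chi(N)\ne0$. Theorem \ref{th:index} gives a compact $\mathfrak g$-manifold $N'$ of smaller dimension with $\chi(N')\ne0$, and an equivariant map $N'\to N$. By induction $\mathfrak g$ has a zero in $N'$. Its image is a zero in $N$.
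\end{proof}

Now let $K$ be essential. By Theorem \ref{th:index} there are a compact connected $\G$-manifold $N$ with $\dim N<n$ and $\chi(N)\ne0$, and an equivariant map $\psi\colon N\to M$ with image in $K$.
\medskip

{\it The real case.} If $n\le2$ then $N$ is a point, since a circle has Euler characteristic zero. If $\G$ is locally supersolvable, each finite subset of $\G$ has a common zero in $N$ by Lemma \ref{le:fix}. By compactness so does $\G$. In either case $\psi$ maps a zero of $\G$ in $N$ to a zero of $\G$ in $K$.
\medskip

{\it The complex case.} Since $N$ is compact, $\V(N)$ is finite-dimensional. So the image $\mathfrak g$ of $\G$ in it generates a connected complex Lie group $G$ acting on $N$. Let $\mathfrak b\subset\mathfrak g$ be the preimage of a Borel subalgebra of the quotient of $\mathfrak g$ by its radical. Then $\mathfrak b$ is solvable, and by Lemma \ref{le:fix} it has a zero $q\in N$.

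By uniqueness of integral curves, the relation $\psi(p)=\psi(p')$ on $N$ is $G$-invariant. Hence
\[
P=\{g\in G:\psi(gq)=\psi(q)\}
\]
is a closed subgroup. It contains the connected subgroup with Lie algebra $\mathfrak b$, so $G/P$ is a flag manifold. The induced holomorphic map $G/P\to M$ is injective and equivariant. It therefore has constant rank and is an embedding. Its image is a $\G$-orbit in $K$.

Finally, $G/P$ has dimension less than $n$ and is a product of flag manifolds of simple quotients of $\mathfrak g$. Under (C) each factor is a point, so the orbit is a zero of $\G$.\qed

\subsection{Proof of Corollary \ref{co:one} for smooth fields}

Let $\FF=\RR$ and $[Y,X]=fX$ with $Y$ and $f$ smooth. Carry out the constructions above with $\G=0$, so that $\I$ is generated by the components of $X$. We show that $Y$ lifts to all the $N_j$. Say that $Y$ preserves an ideal {\em smoothly} if it preserves the ideal of smooth functions that it generates. This holds for $\I$, because $Y(X^i)=fX^i+X(Y^i)$.

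We use the flatness theorem of {\sc Malgrange} \cite[Chapter VI]{Malgrange}: every smooth solution of a finite homogeneous system of linear equations with analytic coefficients is locally a combination of analytic solutions with smooth coefficients.

Suppose $Y$ smoothly preserves an ideal with local generators $g_i$. Apply flatness to the system $Y(g_i)=\sum_j\lambda_{ij}g_j$, whose unknowns are the $\lambda_{ij}$ and the components of $Y$. It shows that $Y$ is locally a smooth combination of analytic fields preserving the ideal. Hence $Y$ lifts smoothly through the principalization, tangent to the centers and to the exceptional hypersurfaces. The local lifts agree because they agree on a dense set.

On $M_k$, flatness applied to $[Y,\xi]\wedge\xi=0$ gives $[Y,\xi]=\mu\xi$ with $\mu$ smooth. If $Y$ smoothly preserves $\I_k$, then (\ref{eq:inv}) shows that it smoothly preserves $\A_k$ and $\B_k$, and hence $\I_{k+1}$. By induction $Y$ is tangent to all the centers of $\pi$ and lifts to a logarithmic field on $\tM$. Like $V$, it then lifts to each $Q_S$.

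Since $K$ is essential, some $N_j$ has $\chi(N_j)\ne0$. The lift of $Y$ vanishes at a point of $N_j$, and the image of this point is a zero of $Y$ in $K$.\qed

\begin{thebibliography}{99}

\bibitem{ABS} S. Alvarez, C. Bonatti and B. Santiago, {\em Existence of common zeros for commuting vector fields on $3$-manifolds II. Solving global difficulties}, arXiv:1710.06743.

\bibitem{BM} E. Bierstone and P. Milman, {\em Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. {\bf128} (1997), 207--302.

\bibitem{Bonatti} C. Bonatti, {\em Champs de vecteurs analytiques commutants, en dimension $3$ ou $4$: existence de z\'eros communs}, Bol. Soc. Brasil. Mat. {\bf22} (1992), 215--247.

\bibitem{BS} C. Bonatti and B. Santiago, {\em Existence of common zeros for commuting vector fields on three manifolds}, Ann. Inst. Fourier {\bf67} (2017), 1741--1781.

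\bibitem{Borel} A. Borel, {\em Groupes lin\'eaires alg\'ebriques}, Ann. of Math. {\bf64} (1956), 20--82.

\bibitem{Davis} M. Davis, {\em Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. {\bf117} (1983), 293--324.

\bibitem{Frisch} J. Frisch, {\em Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. {\bf4} (1967), 118--138.

\bibitem{Hnil} M. W. Hirsch, {\em Fixed points of local actions of nilpotent Lie groups on surfaces}, arXiv:1405.2331.

\bibitem{Hab} M. W. Hirsch, {\em Zero sets of Abelian Lie algebras of vector fields}, J. Lie Theory {\bf27} (2017), 907--914.

\bibitem{HT} M. W. Hirsch and F.-J. Turiel, {\em Zero sets of Lie algebras of analytic vector fields on real and complex $2$-dimensional manifolds, II}, arXiv:1606.08322.

\bibitem{HT2} M. W. Hirsch and F.-J. Turiel, {\em Primary singularities of vector fields on surfaces}, arXiv:1807.04533.

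\bibitem{HW} M. W. Hirsch and A. Weinstein, {\em Fixed points of analytic actions of supersoluble Lie groups on compact surfaces}, Ergodic Theory Dynam. Systems {\bf21} (2001), 1783--1787.

\bibitem{Lima} E. Lima, {\em Common singularities of commuting vector fields on $2$-manifolds}, Comment. Math. Helv. {\bf39} (1964), 97--110.

\bibitem{Malgrange} B. Malgrange, {\em Ideals of Differentiable Functions}, Oxford University Press, 1966.

\bibitem{Morse} M. Morse, {\em Singular points of vector fields under general boundary conditions}, Amer. J. Math. {\bf51} (1929), 165--178.

\bibitem{Plante} J. Plante, {\em Fixed points of Lie group actions on surfaces}, Ergodic Theory Dynam. Systems {\bf6} (1986), 149--161.

\bibitem{Pugh} C. Pugh, {\em A generalized Poincar\'e index formula}, Topology {\bf7} (1968), 217--226.

\bibitem{Sommese} A. Sommese, {\em Borel's fixed point theorem for Kaehler manifolds and an application}, Proc. Amer. Math. Soc. {\bf41} (1973), 51--54.

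\bibitem{Turiel} F.-J. Turiel, {\em Analytic actions on compact surfaces and fixed points}, Manuscripta Math. {\bf110} (2003), 195--201.

\bibitem{Wl} J. W{\l}odarczyk, {\em Resolution of singularities of analytic spaces}, Proceedings of the G\"okova Geometry-Topology Conference 2008 (2009), 31--63.

\end{thebibliography}

\end{document}
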